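\documentclass[11pt]{article}
\usepackage[textwidth=160mm,textheight=215mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{microtype}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Pent}{\mathsf{P}}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\PGL}{PGL}

\begin{document}
\title{\textbf{Pseudo--Anosov subgroups from pentagons of Dehn twists}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the fundamental group of a finite negatively curved complex of right--angled pentagons which folds onto one pentagon is virtually a convex cocompact subgroup of the mapping class group, in every sufficiently large genus. This class includes Bourdon's lattices and admits a Rips construction. We deduce that there are purely pseudo--Anosov free groups of finite rank which are not convex cocompact, answering a question of Farb and Mosher. We also deduce that finitely generated purely pseudo--Anosov groups need not be finitely presented, and that convex cocompactness is undecidable.
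\end{abstract}

\section{Introduction}
Let $S=S_g$ be a closed oriented surface of genus $g\geq 2$, with mapping class group $\Mod(S)$ and curve graph $(C(S),d_S)$. By Masur--Minsky \cite{MM}, a mapping class $f$ is pseudo--Anosov exactly when its stable length
$$\|f\|:=\lim_{j\to\infty}\frac{d_S(x,f^j(x))}{j}$$
is positive. A subgroup of $\Mod(S)$ is \emph{purely pseudo--Anosov} if all its nontrivial elements are pseudo--Anosov. A finitely generated subgroup is \emph{convex cocompact} if it has a quasiconvex orbit in Teichm\"uller space \cite{FM}. We use this notion through the following theorem.

\begin{theorem}\label{cc}
\leavevmode
\begin{enumerate}
\item {\rm(\cite{KL,Ham})} A finitely generated subgroup of $\Mod(S)$ is convex cocompact if and only if its orbit map to $C(S)$ is a quasi--isometric embedding. The same holds if $S$ has a marked point.
\item {\rm(\cite[Theorem 1.2]{FM})} If $1\to\pi_1(S)\to\Gamma\to G\to 1$ is exact and $\Gamma$ is word hyperbolic, then the monodromy $G\to\mathrm{Out}(\pi_1(S))$ has finite kernel and convex cocompact image.
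\end{enumerate}
\end{theorem}

So a torsion--free convex cocompact group is purely pseudo--Anosov for a uniform reason: all its elements make progress in $C(S)$ at a definite rate. In this paper we construct convex cocompact groups with complicated subgroups, and use them to show that a finitely generated group, even a free one, can be purely pseudo--Anosov with no such uniformity.

\subsection{Related results and questions}
\begin{itemize}
\item Long--Morton \cite{LM} and Fathi \cite{Fathi} produce pseudo--Anosov maps by composing a given map with powers of a Dehn twist. Watanabe \cite{Wat} does this with more general pure mapping classes, and certifies the result by proving linear growth of an orbit in $C(S)$. Theorem \ref{cc}(1) is the version of this certificate for a whole subgroup.

\item Farb--Mosher asked whether the certificate always exists for free groups \cite[Question 1.5]{FM}: \emph{is every purely pseudo--Anosov free subgroup of finite rank convex cocompact?}

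\item The answer is yes for subgroups of the point--pushing group, by Kent--Leininger--Schleimer \cite{KLS}; for subgroups of fibered hyperbolic $3$--manifold groups embedded by the Birman sequence, by Dowdall--Kent--Leininger \cite{DKL}; and for subgroups of suitable right--angled Artin subgroups, by Koberda--Mangahas--Taylor \cite{KMT}. Bestvina--Bromberg--Kent--Leininger \cite{BBKL} showed that it is yes for all undistorted subgroups.

\item Kim \cite{Kim} gave an algorithm which halts exactly when a given finite set generates a convex cocompact subgroup. This leaves open whether convex cocompactness can be decided.

\item To our knowledge, the convex cocompact groups in the literature are all virtually free. Kent--Leininger \cite{KL2} constructed purely pseudo--Anosov surface groups and conjectured that they are convex cocompact; see \cite{DDLRS} for a recent account.
\end{itemize}

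\subsection{Results}
Let $\Pent$ be a pentagon whose sides are numbered cyclically by $\Z/5$.

\begin{definition}
A \emph{pentagonal complex} is a connected $2$--complex $X$ with a map $X\to\Pent$ sending each closed cell homeomorphically onto a closed cell, such that no two $2$--cells share two consecutive edges.
\end{definition}

The vertex links of $X$ are simple bipartite graphs. If each $2$--cell is made a regular right--angled hyperbolic pentagon, then $X$ is locally CAT$(-1)$. Hence $\pi_1(X)$ is a torsion--free hyperbolic group when $X$ is finite.

\begin{example}\label{bourdon}
For $m\geq 2$, Bourdon's group \cite{Bou} is
$$B_m:=\langle s_i\ (i\in\Z/5)\mid s_i^m,\ [s_i,s_{i+1}]\rangle .$$
Let $G_m$ be the kernel of $B_m\to(\Z/m)^5$. It is the fundamental group of the pentagonal complex $Y_m$ obtained from $\Pent\times(\Z/m)^5$ by forgetting the $i$th coordinate along side $i$, for each $i$. The universal cover of $Y_m$ is Bourdon's building.
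\end{example}

Here is the main theorem.

\begin{theorem}\label{main}
Let $X$ be a finite pentagonal complex. For every sufficiently large $g$, some finite index subgroup of $\pi_1(X)$ is isomorphic to a convex cocompact subgroup of $\Mod(S_g)$.
\end{theorem}

\begin{remark}
The same holds with $n$--gons in place of pentagons for each $n\geq5$, because a row of $n-4$ successively reflected pentagons is a right--angled $n$--gon. The complex $Y_2$ is a closed surface, but all the corollaries below depend on complexes that branch along their edges. We do not obtain an explicit bound on $g$, and we do not obtain groups of cohomological dimension greater than two.
\end{remark}

The first consequence answers the question of Farb--Mosher.

\begin{corollary}\label{free}
For every sufficiently large $g$, there is a purely pseudo--Anosov free subgroup $F<\Mod(S_g)$ of finite rank which is not convex cocompact. In fact, infinitely many conjugacy classes of $F$ have the same stable length in $C(S_g)$.
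\end{corollary}

The second is a version of the Rips construction \cite{Rips}.

\begin{corollary}\label{rips}
Let $Q$ be a finitely presented group. For every sufficiently large $g$, some torsion--free convex cocompact subgroup of $\Mod(S_g)$ maps onto a finite index subgroup of $Q$ with finitely generated kernel.
\end{corollary}

\begin{corollary}\label{undecidable}
For every sufficiently large $g$, the following hold.
\begin{enumerate}
\item No algorithm decides whether a finite subset of $\Mod(S_g)$ generates a convex cocompact subgroup, even if that subgroup is known to be purely pseudo--Anosov.
\item Some finitely generated purely pseudo--Anosov subgroup of $\Mod(S_g)$ has unsolvable membership problem.
\item Some finitely generated purely pseudo--Anosov subgroup of $\Mod(S_g)$ is not finitely presented.
\end{enumerate}
\end{corollary}

\subsection{Plan of the paper}
In \S\ref{background} we explain the idea, define the bundles that we study, and state three known tools. In \S\ref{warm} we describe a relatively hyperbolic group which models these bundles when the twisting is large. In \S\ref{cover} we choose a branched cover by a $5$--adic argument; this is the central step. In \S\ref{bundles} we prove that the resulting bundles are hyperbolic, which handles the groups $G_m$. Theorem \ref{main} is proved in \S\ref{proofmain}, and the corollaries in \S\ref{corollaries}.

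\section{Background}\label{background}

\subsection{The right--angled Artin approach}
High powers of Dehn twists generate right--angled Artin groups \cite{Kob}. The right--angled Artin group of a pentagon contains one--ended hyperbolic groups; the surface groups of Servatius--Droms--Servatius \cite{SDS} are the first examples, and our action of $G_m$ is modelled on theirs. This alone cannot give pseudo--Anosov groups. Such a subgroup contains nontrivial words in the two twists that commute with a third one, and these words fix the curve of the third twist.

\subsection{Our approach}\label{approach}
We keep the twists and remove the fixed curves. Start with the sphere with five cone points of order two. Each twisting curve bounds a disk with two cone points. In a finite orbifold cover, a component of the preimage of this disk is either an annulus or again a disk with two cone points. We look for a cover in which only disks occur, and then forget its cone points. The fixed curves become inessential. If the forgotten points are far enough apart, negative curvature survives. The difficulty is that both properties must persist under every product of the twists.

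\subsubsection{Twists and bundles}
All indices $i,j$ are in $\Z/5$. Put
$$\pi:=\langle x_0,\dots,x_4\mid x_j^2,\ x_0x_1x_2x_3x_4\rangle,\qquad D_i:=\langle x_{2i},x_{2i+1}\rangle,\qquad c_i:=x_{2i}x_{2i+1}.$$
The group $D_i$ is infinite dihedral. Let $\tau_i\in\Aut(\pi)$ be the Dehn twist which sends $x\mapsto c_ixc_i^{-1}$ for $x\in D_i$ and fixes the other three generators. Then $\tau_i$ commutes with $\tau_{i+1}$. For $k\geq1$, let $\mathcal A_k<\Aut(\pi)$ be generated by the $\tau_i^k$ and the inner automorphisms.

We identify $B_m$ with its Cayley graph for the generating set of all nontrivial powers of the $s_i$. This graph is hyperbolic, and each edge has a type $i$. Its fundamental group is normally generated by the triangles in cosets of the $\langle s_i\rangle$ and by the commutation squares.

\begin{definition}
A \emph{labelling} $\lambda$ of $B_m$ gives each oriented edge a nonzero integer, so that reversing an edge changes the sign, the sum around each triangle is zero, and parallel sides of a commutation square have equal labels.
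\end{definition}

We write $W:=B_2$. A \emph{wall} of $W$ is a parallelism class of edges. Put $W_i:=\langle s_{i-1},s_{i+1}\rangle$. The oriented edges $(\gamma,\gamma s_i)$ and $(\gamma',\gamma's_i)$ are parallel exactly when $\gamma W_i=\gamma'W_i$. So a labelling of $W$ amounts to a free choice of a nonzero integer for each wall, once the walls are oriented.

Given $k$ and a labelling $\lambda$ of $B_m$, there is a unique map $\alpha=\alpha_{k,\lambda}\colon B_m\to\mathcal A_k$ with
$$\alpha(1)=\mathrm{id},\qquad \alpha(\gamma')=\alpha(\gamma)\circ\tau_i^{\,k\lambda(\gamma,\gamma')}\quad\text{for each edge $(\gamma,\gamma')$ of type $i$}.$$

Let $K<\pi$ have finite index, and let $N$ be the subgroup generated by the involutions of $K$. Then $K/N=\pi_1(R)$, where $R$ is the closed surface underlying the orbifold $\mathbb H^2/K$.

\begin{definition}
The graph $E(\lambda,N)$ has vertex set $(N\backslash\pi)\times B_m$. A vertex $(Nw,\gamma)$ is joined to $(Nw\,\alpha(\gamma)(x_j),\gamma)$ for each $j$, and to $(Nw,\gamma')$ for each neighbor $\gamma'$ of $\gamma$.
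\end{definition}

We suppress $k$ in this notation. Here and in quotient graphs we discard loops and merge multiple edges.

\begin{lemma}\label{bundle}
Suppose $\lambda$ is bounded and $R$ has genus at least two. The fibers of $E(\lambda,N)\to B_m$ are uniformly quasi--isometric to $\mathbb H^2$. For each $\kappa$ there is $\kappa'$ such that two vertices at distance at most $\kappa$, with equal or adjacent projections, are joined by a path of length at most $\kappa'$ whose vertices lie over these projections.
\end{lemma}
\begin{proof}
The fiber over $\gamma$ is isomorphic to the Schreier graph of $\alpha(\gamma)^{-1}(N)$ for the generators $x_j$. A copy of $K/N$ acts on it properly and cocompactly. As $K$ has finitely many images under $\Aut(\pi)$, only finitely many such graphs occur.

A path of length at most $\kappa$ from $(Nw,\gamma)$ ends at some $(Nww',\gamma')$, where $w'$ is a product of at most $\kappa$ elements $\alpha(\gamma'')(x_j)$ with $d(\gamma,\gamma'')\leq\kappa$. The automorphisms $\alpha(\gamma)^{-1}\alpha(\gamma'')$ lie in a finite set depending only on $\kappa$, $k$ and the bound on $\lambda$. So $w'$ has bounded length in the generators $\alpha(\gamma)(x_j)$.
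\end{proof}

\subsubsection{Cusped graphs}
Let $Y$ be a connected graph with a family of connected subgraphs $Z$, called \emph{peripheral}, each with its own path metric $d_Z$. The \emph{cusped graph} $Y^h$ is obtained by attaching a \emph{horoball} to each $Z$. Its vertices are the pairs $(z,n)$ with $z$ a vertex of $Z$ and $n\geq0$; we call $n$ the \emph{depth} and $z=(z,0)$ the \emph{foot}. The vertex $(z,n)$ is joined to $(z,n+1)$, and to $(z',n)$ whenever $0<d_Z(z,z')\leq2^n$.

Suppose $Y$ is the Cayley graph of a relatively hyperbolic group, for a finite generating set containing generators of the peripheral subgroups, and the $Z$ are the peripheral cosets. Then $Y^h$ is locally finite and hyperbolic \cite[Theorem 3.25]{GM}. The next fact is well known for groups; we need it without a group action.

\begin{lemma}\label{uncusp}
If $Y^h$ is hyperbolic and the graphs $Z$ are uniformly hyperbolic, then $Y$ is hyperbolic.
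\end{lemma}
\begin{proof}
We use the coarse linear isoperimetric inequality \cite[III.H.2]{BH}. A loop of length $\ell$ in $Y$ bounds a triangulated disk with $O(\ell)$ triangles, whose vertices map to vertices of $Y^h$ so that each triangle has diameter at most a constant $\varepsilon$. Call a triangle deep if it has a vertex of depth greater than $\varepsilon$. A maximal edge--connected union of deep triangles maps into one horoball, at positive depth. Fill in the holes of these unions, and keep the outermost of the resulting subdisks.

A boundary edge of such a subdisk lies in one deep triangle and one triangle that is not deep. So its endpoints have depth at most $\varepsilon$, and their feet are within $2\varepsilon2^{3\varepsilon}$ of each other in the corresponding $Z$. There are $O(\ell)$ such edges. Replace each vertex by its foot and refill the subdisks inside the graphs $Z$, using $O(\ell)$ triangles of bounded diameter. The other triangles are not deep, so they now have bounded diameter in $Y$.
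\end{proof}

\subsubsection{Three key tools}
The first tool is part of the Dehn filling theorem.

\begin{theorem}[{Osin \cite[Theorem 1.1]{Osin}}]\label{osin}
Let $\Lambda_0$ be hyperbolic relative to finitely many subgroups $P$, and let $1\neq w\in\Lambda_0$. There is a finite set $\mathcal F\subset\Lambda_0\setminus\{1\}$ such that, for any normal subgroups $N_P\lhd P$ disjoint from $\mathcal F$, the element $w$ is not in the normal closure of $\bigcup_P N_P$.
\end{theorem}

The second is Gromov's Cartan--Hadamard theorem. Hyperbolicity constants refer to the four point condition.

\begin{theorem}[{\cite{DG}, \cite[Theorem A.1]{Cou}}]\label{CH}
Let $\sigma>10^7\delta$. Suppose every ball of radius $\sigma$ in a length space is $\delta$--hyperbolic, and the fundamental group of the space is normally generated by loops of diameter less than $10^{-5}\sigma$. Then the space is hyperbolic.
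\end{theorem}

The third concerns the graphs $E=E(\lambda,N)$ of Lemma \ref{bundle}, which by that lemma are metric graph bundles in the sense of \cite{MS}. A \emph{$\kappa$--lift} of a geodesic $(\gamma_t)$ in the base is a sequence of vertices over the $\gamma_t$ with consecutive distances at most $\kappa$. We say that $E$ \emph{flares} if for every $\kappa$ there are $n$, $T$ and $\rho>1$ with the following property. For any two $\kappa$--lifts of a geodesic $(\gamma_t)_{|t|\leq n}$, the distances $\ell_t$ between them in the fibers satisfy
$$\ell_0\geq T\ \Longrightarrow\ \max\{\ell_{-n},\ell_n\}\geq\rho\,\ell_0 .$$
By iterating this implication, $n$ may be replaced by any positive multiple of itself.

\begin{theorem}[{Mj--Sardar \cite[Theorem 4.3 and Proposition 5.8]{MS}}]\label{flare}
Under the hypotheses of Lemma \ref{bundle}, the graph $E(\lambda,N)$ is hyperbolic if and only if it flares.
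\end{theorem}

\section{Construction}

\subsection{Warm--up: a model for large twisting}\label{warm}
Let $\Lambda$ be the quotient of $\pi*W$ by the relations
$$[s_i,x_j]=1\qquad\text{for } j\notin\{2i,2i+1\}.$$
It records which generators $\tau_i$ fixes, and forgets what $\tau_i$ does to the other two. Put
$$V_i:=\langle x_{2i},x_{2i+1},s_i\rangle,\qquad P_i:=\langle V_i,W_i\rangle=V_i\times W_i .$$

\begin{lemma}\label{relhyp}
The group $\Lambda$ is hyperbolic relative to $P_0,\dots,P_4$.
\end{lemma}
\begin{proof}
Let $\Lambda^{\pm}$ be the right--angled Coxeter group on generators $h_j,s_i$, in which the commuting pairs are $\{h_j,h_{j+1}\}$, $\{s_i,s_{i+1}\}$, and $\{s_i,h_j\}$ for $j\neq2i$. With $x_j=h_{j-1}h_j$, the group $\pi$ is the rotation subgroup of $\langle h_0,\dots,h_4\rangle$.

The words with an even number of letters $h_j$ form a subgroup of index two. By Reidemeister--Schreier, it is the quotient of $\pi*W*h_0Wh_0$ by the relations
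$$h_0s_ih_0=(h_0h_j)\,s_i\,(h_0h_j)^{-1}\qquad(j\neq2i).$$
Eliminating the generators $h_0s_ih_0$ leaves the relations of $\Lambda$. Indeed, the relations of $h_0Wh_0$ become redundant on choosing $j\notin\{2i,2i+2\}$. So this subgroup is $\Lambda$.

The fifteen noncommuting pairs of generators of $\Lambda^\pm$ fall into the five triples
$$\{h_{2i},s_i\},\qquad\{h_{2i-1},h_{2i+1}\},\qquad\{s_{i-1},s_{i+1}\}.$$
The generators commuting with both members of one pair are exactly the four in the other two pairs of its triple. Let $T_i$ be the set of six generators in the $i$th triple. It follows that any two commuting irreducible nonspherical sets of generators lie in one $T_i$; that $T_i$ contains every generator commuting with an irreducible nonspherical subset of $T_i$; and that $T_i\cap T_{i'}$ is spherical for $i\neq i'$. These are the conditions of Caprace's criterion \cite{Cap}, so $\Lambda^\pm$ is hyperbolic relative to the $\langle T_i\rangle$. Each $\langle T_i\rangle$ meets $\Lambda$ in its index two subgroup $P_i$, and the lemma follows.
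\end{proof}

The group $\Lambda^\pm$ is the reflection group of the right--angled polytope in $\mathbb H^4$ with ten facets \cite{PV}, though we will not use this.

Let $\Pi$ be the kernel of the retraction $\Lambda\to W$. It is the free product of the copies $\gamma\pi\gamma^{-1}$, for $\gamma\in W$, modulo the relations $\gamma x_j\gamma^{-1}=(\gamma s_i)x_j(\gamma s_i)^{-1}$ for $j\notin\{2i,2i+1\}$. Hence a labelling $\lambda$ of $W$ and an integer $k$ define a surjection
$$f_{k,\lambda}\colon\Pi\to\pi,\qquad \gamma x\gamma^{-1}\mapsto\alpha_{k,\lambda}(\gamma)(x)\quad(x\in\pi).$$
Write $\lambda^\gamma$ for the labelling $e\mapsto\lambda(\gamma e)$. For $\eta=u\gamma\in\Lambda$, with $u\in\Pi$ and $\gamma\in W$, the definitions give
\begin{equation}\label{conj}
f_{k,\lambda}(\eta w\eta^{-1})=\beta_\eta\big(f_{k,\lambda^\gamma}(w)\big)\qquad(w\in\Pi),
\end{equation}
where $\beta_\eta\in\mathcal A_k$ is $\alpha_{k,\lambda}(\gamma)$ followed by conjugation by $f_{k,\lambda}(u)$.

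We compute $f_{k,\lambda}$ on $\Pi\cap P_i$. This group has index two in $V_i$, and it is generated by $x_{2i}$, $c_i$ and $y_i:=(x_{2i}s_i)^2$. Since $c_i^{-1}$ is the product of the other three generators of $\pi$, it commutes with $s_i$. So $c_i$ and $y_i$ commute, and $x_{2i}$ inverts both. Every element of $\Pi\cap P_i$ thus has the form $x_{2i}^{\epsilon}c_i^{p}y_i^{q}$, and
\begin{equation}\label{cusp}
f_{k,\lambda}(x_{2i}^{\epsilon}c_i^{p}y_i^{q})=x_{2i}^{\epsilon}\,c_i^{\,p-2kq\lambda(1,s_i)}\in D_i .
\end{equation}

\begin{lemma}\label{survive}
Let $\lambda$ be a labelling of $W$ and let $1\neq w\in\Pi$. Then $f_{k,\lambda}(w)\neq1$ for all large $k$.
\end{lemma}
\begin{proof}
The elements $f_{k,\lambda}(w)$ depend only on the labels of a finite set of walls, which we may take to include every type. The subgroups $W_i$ are retracts of the residually finite group $W$, so they are separable. Choose a finite index normal subgroup $W'\lhd W$ such that these walls, taken with both orientations, lie in distinct $W'$--orbits. By normality, $W'$ reverses no wall. Changing the other labels, we may assume that $\lambda$ is $W'$--invariant.

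By (\ref{conj}), $\ker f_{k,\lambda}$ is normal in the finite index subgroup $\Lambda_0:=\Pi\rtimes W'$ of $\Lambda$. The group $\Lambda_0$ is hyperbolic relative to finitely many subgroups of the form $\Lambda_0\cap\gamma P_i\gamma^{-1}$ with $\gamma\in W$. The kernel is normally generated by the relations
$$(\gamma s_i)x_j(\gamma s_i)^{-1}=\gamma\,\tau_i^{\,k\lambda(\gamma,\gamma s_i)}(x_j)\,\gamma^{-1}\qquad(j=2i,\,2i+1),$$
because modulo these relations $\Pi$ is generated by $\pi$, on which $f_{k,\lambda}$ is the identity. Both sides of such a relation lie in $\gamma P_i\gamma^{-1}$. So $\ker f_{k,\lambda}$ is the normal closure of its intersections with the peripheral subgroups of $\Lambda_0$. Labels are nonzero, so by (\ref{conj}) and (\ref{cusp}) these intersections miss any given nontrivial element when $k$ is large. Now apply Theorem \ref{osin}.
\end{proof}

\subsection{The branched cover}\label{cover}
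The following proposition supplies the cover described in \S\ref{approach}. Part (2) says that the twisting curves become inessential. Part (3) will say that the forgotten points are far apart.

\begin{proposition}\label{goodcover}
Let $m\geq2$, and let $\mathcal S\subset\Pi$ be a finite set of elements $w$ with $w^2\neq1$. There are $k\geq1$ and a subgroup $K<\pi$ of finite index $\nu$ such that the subgroup $N$ generated by the involutions of $K$ satisfies:
\begin{enumerate}
\item $K/N$ is the fundamental group of a closed surface of genus at least two;
\item $N\cap\beta(D_i)$ has index at most $\nu$ in $\beta(D_i)$, for all $i$ and all $\beta\in\mathcal A_k$;
\item $\beta(f_{k,\lambda}(w))\notin N$, for all $w\in\mathcal S$, all $\beta\in\mathcal A_k$, and all labellings $\lambda$ of $W$ with $|\lambda|<m$.
\end{enumerate}
\end{proposition}

We will take $K$ to be a point stabilizer for an action on a finite projective line. The integer $k$ will be $5$--adically small, so that the twists hardly change this action. Let $\Z_5$ denote the $5$--adic integers. For an element of $\PGL_2$ represented by a matrix $A$, put
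$$J(A):=\frac{(\tr A)^2}{\det A}=1+\tr\Ad(A),\qquad \Delta(A):=J(A)\,(J(A)-4),$$
where $\Ad$ is the three--dimensional adjoint representation.

\begin{lemma}\label{rep}
There is a homomorphism $\phi^*\colon\pi\to\PGL_2(\Z_5)$ such that:
\begin{enumerate}
\item each $\phi^*(x_j)$ is represented by a matrix $A$ of trace zero with $-\det A$ a square;
\item each $J(\phi^*(c_i))$ is congruent to $1$ modulo $5$, but not modulo $25$;
\item $\Delta(\phi^*(w))\neq0$ whenever $w^2\neq1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take the rational quaternion algebra with $\mathbf i^2=\mathbf j^2=3$ and $\mathbf{ij}=-\mathbf{ji}=3\mathbf k$. The square of $a\mathbf i+b\mathbf j+c\mathbf k$ is $3a^2+3b^2-c^2$. The algebra embeds in $M_2(\mathbb R)$, and $\Z_5[\mathbf i,\mathbf j]\cong M_2(\Z_5)$ because $3$ is a $5$--adic unit. Consider the pure quaternions
$$q_0=(1,0,0),\quad q_1=(0,1,0),\quad q_2=(2,0,3),\quad q_3=(1,1,2),\quad q_4=(0,2,3).$$
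Their squares are $3,3,3,2,3$. Cyclically consecutive ones are orthogonal, so they anticommute. Hence $x_j\mapsto q_{j-1}q_j$ defines a homomorphism $\phi^*$ to $\PGL_2(\Z_5)$.

We have $(q_{j-1}q_j)^2\in\{-9,-6\}$, and both numbers are squares in $\Z_5$. This gives (1). For $j=0,\dots,4$, the numbers
$$J(q_jq_{j+2})=\frac{4\langle q_j,q_{j+2}\rangle^2}{q_j^2\,q_{j+2}^2}$$
are $16,6,36,6,16$. This gives (2).

Over $\mathbb R$, the $q_j$ are reflections in five distinct lines of $\mathbb H^2$, with consecutive lines perpendicular. Nonconsecutive lines have a common perpendicular and so are disjoint. The lines therefore bound a right--angled pentagon, and $\pi$ maps isomorphically onto a cocompact Fuchsian group. If $w^2\neq1$, the image of $w$ is hyperbolic, so the rational number $J(\phi^*(w))$ exceeds $4$. This gives (3).
\end{proof}

Let $\mathcal R$ be the compact space of homomorphisms $\pi\to\PGL_2(\Z_5)$ congruent to $\phi^*$ modulo $25$. Every $\phi\in\mathcal R$ has properties (1) and (2) of Lemma \ref{rep}.

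\begin{lemma}\label{dihedral}
Let $\phi\in\mathcal R$. Then $\phi(c_i)^3\equiv1$ modulo $5$, and all orbits of $\phi(c_i)$ on $\mathbb P^1(\Z_5)$ are infinite. For each $b\geq1$, every point of $\mathbb P^1(\Z/5^b)$ is fixed by $\phi(x)$ for some involution $x\in D_i$.
\end{lemma}
\begin{proof}
Let $C$ represent $\phi(c_i)$. Its discriminant is congruent to $-3(\tr C)^2$ modulo $5$, which is not a square. So $\mathfrak o=\Z_5[C]$ is the ring of integers in the unramified quadratic extension of $\mathbb Q_5$, and $\Z_5^2\cong\mathfrak o$ as $\mathfrak o$--modules. The map $t\mapsto t/\bar t$ identifies $\mathbb P^1(\Z_5)=\mathfrak o^\times/\Z_5^\times$ with the group $U\cong\Z/6\times\Z_5$ of elements of norm one.

The matrix $C$ acts on $U$ as multiplication by its eigenvalue ratio $\mu$. Since $\mu+\mu^{-1}+2=J(C)$, we have
$$\mu^3-1=\mu(\mu-1)(J(C)-1).$$
Thus $\mu$ has order three modulo $5$, and $\mu^3-1$ has valuation exactly one. It follows that $\langle\mu\rangle$ is dense in the group of squares $U^2\cong\Z/3\times\Z_5$. This proves the first two assertions.

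The element $\phi(x_{2i})$ inverts $\phi(c_i)$. A representing matrix therefore normalizes $\mathfrak o$ without centralizing it, and so it is antilinear. Hence it acts on $U$ by $u\mapsto a/u$ for some $a\in U$. It has a fixed point by Lemma \ref{rep}(1), so $a\in U^2$. Given $u\in U$, choose $n\in\Z$ with $\mu^n$ close to $u^2/a$. The involution $c_i^nx_{2i}$ sends $u$ to $\mu^na/u$, which is as close to $u$ as we wish.
\end{proof}

\begin{proof}[Proof of Proposition \ref{goodcover}]
\emph{Step 1: the twists depend analytically on $k$.}
Let $\mathcal O$ be the ring of formal power series in $z$ whose coefficients are continuous functions $\mathcal R\to\Z_5$. It is $5$--adically complete and torsion--free, and its elements can be evaluated at any $(\phi,z)\in\mathcal R\times5\Z_5$.

Fix indices $i_1,\dots,i_l$ and integers $n_1,\dots,n_l$. We claim that there are matrices $\Phi_j\in M_3(\mathcal O)$, congruent to $\Ad\phi^*(x_j)$ modulo $5$, with
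$$\Phi_j(\phi,z)=\Ad\phi\big(\tau_{i_1}^{3zn_1}\cdots\tau_{i_l}^{3zn_l}(x_j)\big)\qquad\text{for all }\phi\in\mathcal R,\ z\in5\Z .$$
This is clear for $l=0$. Suppose it holds for one word, and append $\tau_i^{3zn}$ on the right. The matrix $\Psi=(\Phi_{2i}\Phi_{2i+1})^3$ lies in $I+5M_3(\mathcal O)$. So $\exp(nz\log\Psi)$ is defined and lies in $I+5M_3(\mathcal O)$. Conjugating $\Phi_{2i}$ and $\Phi_{2i+1}$ by it gives the matrices for the longer word, which proves the claim.

For $w\in\mathcal S$ and $|\lambda|<m$, it follows that $\Delta\big(\phi(f_{3z,\lambda}(w))\big)$ is given, for positive $z\in5\Z$, by an element of $\mathcal O$. Each $w$ involves only finitely many labels, so finitely many elements of $\mathcal O$ account for all pairs $(w,\lambda)$. Let $\Theta=\sum_n\Theta_nz^n$ be their product. By Lemma \ref{survive} applied to $w^2$, and by Lemma \ref{rep}(3), we have $\Theta(\phi^*,z)\neq0$ for all large $z\in5\Z$. So $\Theta\neq0$.

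\emph{Step 2: the choice of $k$.}
Let $n$ be least such that $\Theta_n$ is not identically zero, and choose $\phi_0\in\mathcal R$ with $\Theta_n(\phi_0)\neq0$. Choose $e\geq2$ so large that $|\Theta_n|_5$ is constant and greater than $5^{-e}$ on
$$\mathcal U:=\{\phi\in\mathcal R\mid\phi\equiv\phi_0\bmod5^e\}.$$
Put $k:=3\cdot5^e$. Then $|\Theta(\phi,5^e)|_5=|\Theta_n(\phi_0)|_5\cdot 5^{-en}$ for all $\phi\in\mathcal U$. Every factor of $\Theta$ takes values in $\Z_5$. So, for all large $b$,
\begin{equation}\label{nonzero}
\Delta\big(\phi(f_{k,\lambda}(w))\big)\not\equiv0\pmod{5^b}\qquad\text{for all }\phi\in\mathcal U,\ w\in\mathcal S,\ |\lambda|<m .
\end{equation}
By Lemma \ref{dihedral}, $\phi(c_i)^k\equiv1$ modulo $5^e$ for all $\phi\in\mathcal U$. So $\mathcal U$ is invariant under precomposition with $\tau_i^{\pm k}$. Consequently,
\begin{equation}\label{orbit}
\text{for every }\beta\in\mathcal A_k,\ \ \phi_0\circ\beta\text{ is conjugate in }\PGL_2(\Z_5)\text{ to a member of }\mathcal U .
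\end{equation}

\emph{Step 3: the choice of $K$.}
Take $b$ large, and let $K$ be the stabilizer of $[1:0]\in\mathbb P^1(\Z/5^b)$ under $\phi_0$. By Lemma \ref{dihedral}, its index $\nu$ tends to infinity with $b$. Each $x_j$ fixes exactly two points of $\mathbb P^1(\Z/5^b)$, so $\mathbb H^2/K$ has at most ten cone points. As $\pi$ has Euler characteristic $-1/2$, the underlying surface has Euler characteristic at most $5-\nu/2$. This is negative for large $b$, which proves (1).

By (\ref{orbit}) and Lemma \ref{dihedral}, $K\cap\beta(D_i)$ contains an involution. A subgroup of the infinite dihedral group which contains an involution is generated by involutions. So $K\cap\beta(D_i)\subset N$, which proves (2).

Modulo $5^b$, the group $\phi_0(K)$ is upper triangular. The ratio of the diagonal entries is a homomorphism $K\to(\Z/5^b)^\times$. It equals $\pm1$ on involutions, hence on all of $N$. Therefore $J\circ\phi_0$ is $0$ or $4$ modulo $5^b$ on $N$, and so $\Delta\circ\phi_0\equiv0$ modulo $5^b$ on $N$. Now (3) follows from (\ref{nonzero}) and (\ref{orbit}).
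\end{proof}

\subsection{Hyperbolicity of the bundles}\label{bundles}
We first give a criterion for a quotient to be hyperbolic, in the spirit of the small cancellation theory of Delzant--Gromov \cite{DG}.

\begin{lemma}\label{quotient}
Let $Y$ be a connected hyperbolic graph and let $L\geq1$. There is $r$ with the following property. Let $M$ be a group of automorphisms of $Y$ such that:
\begin{itemize}
\item $M$ is generated by elements each of which moves some vertex by at most $L$;
\item whenever finitely many elements of $M$ all move one vertex by at most $r$, there is a vertex which they all move by at most $L$.
\end{itemize}
Then $M\backslash Y$ is hyperbolic.
\end{lemma}
\begin{proof}
Let $Y$ be $\delta$--hyperbolic. Increasing $L$, we may assume that $\pi_1(Y)$ is normally generated by loops of length at most $L$. Put
$$\delta':=\delta+2L,\qquad\sigma:=10^8(2\delta'+2),\qquad r:=4(\sigma+1).$$
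We check the hypotheses of Theorem \ref{CH}.

Let $\Omega$ be the quotient of $\pi_1(M\backslash Y)$ by all loops of length at most $L$. Fix a vertex $v_0$ of $Y$, and send $\eta\in M$ to the image of a path from $v_0$ to $\eta v_0$. This is a well--defined homomorphism $M\to\Omega$. It is onto because edge paths lift, and it kills the given generators. So $\Omega$ is trivial.

Next take four vertices in a ball of radius $\sigma+1$ about a vertex of $M\backslash Y$, with mutual distances $\bar d_{ab}$. Lift them to $v_1,\dots,v_4$ within $\sigma+1$ of a vertex $v$. Choose $\eta_{ab}\in M$ with $\bar d_{ab}=d(v_a,\eta_{ab}v_b)$. Each $\eta_{ab}$ moves $v$ by at most $r$, so they all move some vertex $o$ by at most $L$. Put
$$p_{ab}:=\tfrac12\big(d(o,v_a)+d(o,v_b)-\bar d_{ab}\big).$$
We have $\bar d_{ac}\leq d(v_a,\eta_{ab}\eta_{bc}v_c)$. The four point condition for $o$, $v_a$, $\eta_{ab}v_b$, $\eta_{ab}\eta_{bc}v_c$ therefore gives
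$$p_{ac}\geq\min\{p_{ab},p_{bc}\}-\delta' .$$
If $p_{13}$ is the largest of $p_{13},p_{14},p_{23},p_{24}$, we get $p_{12}\geq p_{23}-\delta'$ and $p_{34}\geq p_{14}-\delta'$. By symmetry, in all cases
$$p_{12}+p_{34}\geq\min\{p_{13}+p_{24},\ p_{14}+p_{23}\}-2\delta' .$$
This is the four point condition for the $\bar d_{ab}$ with constant $2\delta'$. Allowing also points on edges, balls of radius $\sigma$ in $M\backslash Y$ are $(2\delta'+2)$--hyperbolic.
\end{proof}

We now fix the constants. Let $Y$ be the Cayley graph of $\Lambda$ for the generators $x_j,s_i$, with the cosets of the $P_i$ as peripheral subgraphs. By Lemma \ref{relhyp}, $Y^h$ is hyperbolic. Choose $L\geq1$ so that every finite group of automorphisms of $Y^h$ has a vertex orbit of diameter at most $L$ \cite[III.$\Gamma$.3]{BH}. Let $r$ be given by Lemma \ref{quotient} for $Y^h$ and $L$, and consider the finite set
$$\mathcal S:=\{w\in\Pi\mid d_{Y^h}(1,w)\leq6r,\ w^2\neq1\}.$$
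None of this depends on $k$. Now fix $m\geq2$, and let $k$, $K$, $N$, $\nu$ be given by Proposition \ref{goodcover}.

\begin{proposition}\label{thin}
The graph $E(\lambda,\beta(N))$ is hyperbolic for every $\beta\in\mathcal A_k$ and every labelling $\lambda$ of $W$ with $|\lambda|<m$.
\end{proposition}
\begin{proof}
The conclusions of Proposition \ref{goodcover} also hold for $\beta(K)$, so we may assume $\beta=\mathrm{id}$. Write $f=f_{k,\lambda}$, $E=E(\lambda,N)$ and $M=f^{-1}(N)<\Pi$. The map
$$Mu\gamma\mapsto(Nf(u),\gamma)\qquad(u\in\Pi,\ \gamma\in W)$$
is an isomorphism $M\backslash Y\to E$.

Give $E$ one peripheral subgraph for each $M$--orbit of cosets $\eta P_i$, namely the image of the coset. This image is the quotient of the Cayley graph of $P_i=V_i\times W_i$ by $\eta^{-1}M\eta\cap P_i$. By (\ref{conj}), (\ref{cusp}) and Proposition \ref{goodcover}(2), that subgroup lies in $V_i$ with index at most $2\nu$. So each peripheral subgraph of $E$ is the product of a line and a connected graph with at most $2\nu$ vertices. These graphs are uniformly hyperbolic. The quotient of a horoball is the horoball on the quotient graph, so $M\backslash Y^h=E^h$. By Lemma \ref{uncusp}, it suffices to check the two hypotheses of Lemma \ref{quotient} for $M$ acting on $Y^h$.

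Note that finitely many elements preserving one horoball move all its sufficiently deep vertices over a given foot by at most $1$. The group $M$ is generated by the involutions of $K<\pi<\Pi$ and by $\ker f$. The relations displayed in the proof of Lemma \ref{survive} normally generate $\ker f$ in $\Pi$ for any labelling. So $\ker f$ is generated by elements which preserve horoballs. This gives the first hypothesis.

For the second, consider finitely many elements of $M$ moving a vertex $v$ by at most $r$. If $v$ has depth greater than $r$, they preserve its horoball, and we are done. Otherwise $v$ is within $r$ of some $\eta\in\Lambda$. Write any one of the elements, or any product of two of them, as $\eta w\eta^{-1}$. Then $w\in\Pi$ and $d_{Y^h}(1,w)\leq6r$. Since $f(\eta w\eta^{-1})\in N$, equation (\ref{conj}) and Proposition \ref{goodcover}(3) show that $w\notin\mathcal S$. Hence $w^2=1$. So the elements have order at most two and commute. They generate a finite group, which has a vertex orbit of diameter at most $L$.
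\end{proof}

We pass from $W$ to $B_m$ one geodesic at a time.

\begin{theorem}\label{thick}
Let $R$ be the surface with $\pi_1(R)=K/N$. There are a finite index subgroup $G<G_m$ and a homomorphism $G\to\Aut(\pi_1(R))$ which induces an isomorphism of $G$ with a convex cocompact subgroup of $\Mod(R)$.
\end{theorem}
\begin{proof}
Let $\epsilon_i(\gamma)\in\{0,\dots,m-1\}$ be the $i$th coordinate of $\gamma\in B_m$ in $(\Z/m)^5$. Label an edge $(\gamma,\gamma')$ of type $i$ by the integer $\epsilon_i(\gamma')-\epsilon_i(\gamma)$. This is a $G_m$--invariant labelling $\lambda$ of $B_m$ with $|\lambda|<m$. Write $\alpha=\alpha_{k,\lambda}$ and $E=E(\lambda,N)$. We show that $E$ flares.

The sequence of types along a geodesic of $B_m$ is a geodesic word in $W$. Otherwise two equal letters could be brought together by commutations, and this would also shorten the word in $B_m$. A geodesic of $W$ crosses each wall at most once, so its edges may be labelled arbitrarily. Every wall has infinite $W$--orbit, so by Neumann's lemma any finite set of walls can be translated off any other. Placing countably many finite geodesics on disjoint sets of walls, we obtain one labelling $\lambda'$ of $W$, with $|\lambda'|<m$, such that for every finite geodesic $(\gamma_t)$ of $B_m$ some geodesic $(\gamma'_t)$ of $W$ has the same types and labels.

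For such a pair, $\beta=\alpha_{k,\lambda'}(\gamma'_t)\,\alpha(\gamma_t)^{-1}\in\mathcal A_k$ does not depend on $t$. The map
$$(Nw,\gamma_t)\mapsto(\beta(N)\beta(w),\gamma'_t)$$
identifies the part of $E$ over $(\gamma_t)$ with the part of $E(\lambda',\beta(N))$ over $(\gamma'_t)$. It preserves distances in fibers, and by Lemma \ref{bundle} it takes $\kappa$--lifts to $\kappa'$--lifts. There are only finitely many subgroups $\beta(N)$. Each $E(\lambda',\beta(N))$ flares, by Proposition \ref{thin} and Theorem \ref{flare}. So these bundles have common flaring constants for $\kappa'$, and those are flaring constants of $E$ for $\kappa$. By Theorem \ref{flare}, $E$ is hyperbolic.

Since $\lambda$ is invariant, $\alpha(\eta\gamma)=\alpha(\eta)\alpha(\gamma)$ for $\eta\in G_m$ and $\gamma\in B_m$. Let $G<G_m$ be the finite index subgroup of those $\eta$ for which $\alpha(\eta)$ preserves $K$ and induces an orientation preserving automorphism of $K/N$. The group $(K/N)\rtimes G$ acts on the locally finite graph $E$ by
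$$(x,\eta)\cdot(Nw,\gamma)=(Nx\,\alpha(\eta)(w),\ \eta\gamma).$$
The action on vertices is free and has finitely many orbits. So $\pi_1(R)\rtimes G$ is hyperbolic. As $G$ is torsion--free, Theorem \ref{cc}(2) finishes the proof.
\end{proof}

\subsection{The main theorem}\label{proofmain}
It remains to treat other complexes and other genera.

\begin{proposition}\label{embed}
Let $X$ be a finite pentagonal complex. Some finite index subgroup of $\pi_1(X)$ is isomorphic to an undistorted subgroup of $G_m$ for some $m$.
\end{proposition}
\begin{proof}
Divide each pentagon into five squares by joining its center to the midpoints of its sides. This makes every pentagonal complex a nonpositively curved square complex. In this proof, paths and distances are taken in the subdivided $1$--skeleta. The universal covers $\widetilde Y_m$ are hyperbolic with a constant independent of $m$, being uniformly quasi--isometric to CAT$(-1)$ spaces. So there is $\ell$, independent of $m$, such that $\ell$--local geodesics in $\widetilde Y_m$ are uniform quasi--geodesics.

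The pentagon $\Pent$ has five hyperplanes. The one of type $i$ runs between side $i$ and the path $\zeta_i$ which joins the midpoints of sides $i\pm1$ through the center. An \emph{$i$--piece} of a pentagonal complex is a component of the complement of the preimage of side $i$. An $i$--piece of $\widetilde X$ deformation retracts to the subcomplex spanned by its vertices. This subcomplex is convex and meets no hyperplane of type $i$.

The stabilizer of a piece acts cocompactly on this subcomplex, so it is quasiconvex in $\pi_1(X)$. Quasiconvex subgroups of cubulated hyperbolic groups are separable, by Agol \cite{Agol} and Haglund--Wise \cite{HW}. There are finitely many orbits of pairs of pieces at distance at most $\ell$. Hence there is a finite regular cover $X'\to X$ such that distinct $i$--pieces of $\widetilde X$ at distance at most $\ell$ have distinct images in $X'$.

Choose $m$ large, and number the $i$--pieces of $X'$ by distinct elements of $\Z/m$, for each $i$. These numbers and the map to $\Pent$ define a map $X'\to Y_m$. Let $\psi\colon\widetilde X\to\widetilde Y_m$ be a lift. We claim that $\psi$ takes geodesics of length at most $\ell$ to geodesics.

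Let $p$ be a shortest counterexample. Write $p=e\,w\,e'$, where $e$ and $e'$ are edges. By minimality, $\psi(e)$ and $\psi(e')$ cross the same hyperplane, say of type $i$, and the geodesic $\psi(w)$ runs along one side of its carrier. There are two cases.
\begin{itemize}
\item The path $w$ lies over $\zeta_i$. Each vertex over $\zeta_i$ is on exactly one edge crossing a hyperplane of type $i$, and each edge over $\zeta_i$ is in a square meeting such a hyperplane. Following these squares along $w$, we see that $e$ and $e'$ cross the same hyperplane.
\item The path $w$ lies over side $i$. The endpoints of $\psi(p)$ are joined along the other side of the carrier, so they have the same $i$th coordinate. By the choice of $X'$, the endpoints of $p$ lie in one $i$--piece. So $p$ extends to a loop which crosses hyperplanes of type $i$ only at $e$ and $e'$. Hyperplanes separate $\widetilde X$, so $e$ and $e'$ cross the same one.
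\end{itemize}
In both cases $p$ is not a geodesic, a contradiction. Thus $\psi$ is a quasi--isometric embedding, and so is $\pi_1(X')\to G_m$. Its kernel is finite, hence trivial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{cc}(1), an undistorted subgroup of a convex cocompact group is convex cocompact. So by Proposition \ref{embed} it suffices to treat $G_m$.

Take $G$ and $R$ from Theorem \ref{thick}, and let $g_0$ be the genus of $R$. The homomorphism to $\Aut(\pi_1(R))$ embeds $G$ in the mapping class group $\Mod(R,*)$ of $R$ with a marked point. The forgetful map $C(R,*)\to C(R)$ is equivariant and Lipschitz. So $G$ is convex cocompact in $\Mod(R,*)$.

For large $g$, write $2g-2=n(2g_0-1)-p$ with $1\leq p\leq2g_0-1$. Then $n-p$ is even and $n\geq2p$. Choose a permutation of $n$ letters with $p$ cycles, all of length at least two. It is even, hence a commutator \cite{Ore}. Realize this commutator on the first handle of $R$, send one generator of the second handle to an $n$--cycle, and send the remaining standard generators to the identity. We obtain a connected cover $S_g\to R$ of degree $n$ which is branched only over $*$ and is ramified at every preimage of $*$.

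Quadratic differentials with at most a simple pole at $*$ pull back to holomorphic ones. So the induced map of Teichm\"uller spaces $\mathcal T(R,*)\to\mathcal T(S_g)$ is an isometric embedding, and it takes geodesics to geodesics. A finite index subgroup of $G$ lifts to $S_g$. The lifts form a subgroup of $\Mod(S_g)$ which is a finite extension of it and has a quasiconvex orbit. A torsion--free finite index subgroup of this group is the one required.
\end{proof}

\subsection{The corollaries}\label{corollaries}
We adapt the construction of Rips \cite{Rips}. Wise \cite{Wise} gave a version of it using right--angled pentagons; here we need in addition the map to $\Pent$.

\begin{lemma}\label{complexes}
\leavevmode
\begin{enumerate}
\item There is a finite pentagonal complex whose fundamental group is an ascending HNN extension of a nontrivial free group of finite rank.
\item For each finitely presented group $Q$, there is a finite pentagonal complex whose fundamental group maps onto $Q$ with finitely generated kernel.
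\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Sigma$ be a nonempty finite alphabet, together with a finite list of positive words of length two or three, called relators. Let $n$ be large. The complex $X$ has one vertex over each corner of $\Pent$. Over side $j$ it has edges
$$a_j^t,\qquad u_{j,s}^t,\qquad d_{j,s}^t\qquad(1\leq t\leq n,\ s\in\Sigma),$$
oriented in the cyclic direction. We attach pentagons along the following words of length five, in which each blank $\square$ is to be filled by an $a$--edge over the appropriate side:
\begin{align}
&u_{j-1,s}^t\ a_j^t\ d_{j+1,s}^t\ \square\ \square; \tag{I}\\
&u_{j-1,s}^t\ d_{j,s}^{t'}\ \square\ \square\ \square,\qquad\text{where } t'\in\{t,t+1\}\text{ and } t'\leq n;\tag{II}\\
&u_{1,s_1}^t\cdots u_{l,s_l}^t\ \square\cdots\square,\qquad\text{where $s_1\cdots s_l$ is the $t$th relator}.\tag{III}
\end{align}
There are at most $cn$ words, where $c=15|\Sigma|+1$. Before the blanks are filled, no pair of consecutive edges is repeated and each edge occurs at most $2c$ times. Fill the blanks one at a time, keeping both properties. At each step the first property excludes at most $4c$ edges, and the second at most $n/2$. So this is possible when $n>8c$, and the resulting $X$ is a pentagonal complex.

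Let $X_0$ be the graph of $a$--edges, and let $H$ be the image of $\pi_1(X_0)$ in $\pi_1(X)$. It is finitely generated. It is nontrivial, since the loop $a_0^1(a_0^2)^{-1}$ is a local geodesic.

Fix $s$ and write $u_j=u_{j,s}^1$. For each $j$, the $2n-1$ relations (II) can be used to eliminate all the edges $u_{j-1,s}^t$ and $d_{j,s}^t$ except $u_{j-1}$. They take the forms $w\,u_{j-1}$ and $u_{j-1}^{-1}w$ respectively, with $w$ a path in $X_0$. The relations (I) then read
\begin{equation}\label{torus}
u_{j-1}\,a_j^t\,u_j^{-1}=\text{a path in }X_0 .
\end{equation}
These are the relations of the mapping torus of a map $X_0\to X_0$.

For (1), take one letter and no relators. Then $\pi_1(X)$ is the mapping torus of an endomorphism $\theta$ of the free group $F_0=\pi_1(X_0)$. The ranks of the groups $\theta^p(F_0)$ are eventually constant. Free groups of finite rank are Hopfian, so the kernels of the $\theta^p$ are eventually constant too. Hence $H\cong F_0/\ker\theta^p\cong\theta^p(F_0)$ for large $p$. So $H$ is free, and $\pi_1(X)$ is an ascending HNN extension of $H$.

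For (2), present $Q$ by positive relators of length two or three so that every letter occurs in a relator. This is done by adding letters for inverses and subdividing the relators. Collapse a maximal tree of $X_0$, so that edges become elements of $\pi_1(X)$. By (\ref{torus}), every $u$--edge satisfies $uHu^{-1}\subset H$, and any two $u$--edges $u,u'$ with the same letter satisfy $Hu=Hu'$. A relation (III) says that a product of two or three $u$--edges lies in $H$. For these edges the inclusions $uHu^{-1}\subset H$ must then be equalities. So all $u$--edges, and hence all edges, normalize $H$. Killing the $a$--edges in (I)--(III) gives $\pi_1(X)/H\cong Q$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{free}]
Let $\pi_1(X)$ be the ascending HNN extension of Lemma \ref{complexes}(1), with base $H$ and stable letter $u$. Let $\chi\colon\pi_1(X)\to\Z$ kill $H$ and send $u$ to $1$. By Theorem \ref{main}, a finite index subgroup $G<\pi_1(X)$ is convex cocompact in $\Mod(S_g)$. Then $F:=G\cap H$ is a nontrivial purely pseudo--Anosov free group of finite rank.

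Choose $1\neq w\in F$ and $p\geq1$ with $u^p\in G$. The elements $w_n=u^{pn}wu^{-pn}$, for $n\geq0$, lie in $F$ and have the same stable length. Suppose $w_n$ and $w_{n'}$ were conjugate in $F$ with $n\neq n'$. Then $w_n$, which has infinite order and lies in $\ker\chi$, would commute with an element outside $\ker\chi$. This gives a copy of $\Z^2$ in a hyperbolic group, which is impossible. So the $w_n$ lie in distinct conjugacy classes of $F$.

If the orbit map $F\to C(S_g)$ were a quasi--isometric embedding, stable length would be at least a fixed positive multiple of cyclically reduced word length. Only finitely many conjugacy classes could then have a given stable length. So $F$ is not convex cocompact, by Theorem \ref{cc}(1).
\end{proof}

\begin{proof}[Proof of Corollary \ref{rips}]
Apply Theorem \ref{main} to the complex of Lemma \ref{complexes}(2). Passing to a finite index subgroup keeps the kernel finitely generated.
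\end{proof}

\begin{proof}[Proof of Corollary \ref{undecidable}]
Let $F_a$ be a free group of finite rank $a$. By the theorems of Novikov--Boone and Adian--Rabin \cite[Chapter IV]{LS}, if $a$ is large then some finite presentation on $a$ generators has unsolvable word problem, and no algorithm decides which finite presentations on $a$ generators define finite groups. Apply Corollary \ref{rips} to $F_2\times F_2$ and pass to a further finite index subgroup. For some such $a$, we obtain a torsion--free convex cocompact group $G<\Mod(S_g)$ and a surjection $G\to F_a\times F_a$ with finitely generated kernel $H$. The kernel is infinite, because $G$ is hyperbolic. Every subgroup of $G$ is purely pseudo--Anosov.

We use Mihailova's fiber products \cite[Chapter IV]{LS}. Given a finite presentation of a group $T$ on $a$ generators, let $H_T<G$ be the preimage of
$$\{(v,w)\in F_a\times F_a\mid v=w\text{ in }T\}.$$
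This fiber product has index $|T|$. It is generated by the diagonal and the pairs $(v,1)$ with $v$ a relator, so a finite generating set of $H_T$ can be computed from the presentation.

If $T$ is finite, then $H_T$ is convex cocompact. If $T$ is infinite, then $H_T$ has infinite index in $G$ and contains an infinite normal subgroup of $G$. So it is not quasiconvex in $G$, and by Theorem \ref{cc}(1) it is not convex cocompact. This proves (1). If $T$ has unsolvable word problem, then membership in $H_T$ is undecidable, which proves (2).

For (3), note that $G$ has cohomological dimension two. If $H$ were finitely presented, it would be hyperbolic by Gersten \cite{Ger}. It is nonelementary, being infinite and normal in $G$. So $G/H=F_a\times F_a$ would be hyperbolic by Mosher \cite{Mos}, which is false.
\end{proof}

\end{document}
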